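# Wonderful manifolds of oriented matroids and complex tropical linear spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Chow ring of every orientable matroid, realizable or not, is the integral cohomology ring of a closed, simply connected, smooth almost complex manifold. The Chern classes of this manifold are those of the tangent class of the matroid.

The construction starts from the covectors of an oriented matroid over the complex tropical hyperfield. Using angle sets and covers by sectors, we show that they form a cone over a homotopy complex projective space. Blowing up this space along the flats gives a finite complex with the required cohomology ring. We then carry a normal map through the blow-ups and show that its surgery obstruction vanishes.

## 1. Introduction

Much of modern matroid theory proceeds as though every matroid came from a smooth projective variety. Let $M$ be a loopless matroid of rank $d+1$ on a set $E$. Its *Chow ring* $A^*(M)$ is generated over $\mathbb Z$ by variables $x_F$, indexed by the nonempty proper flats. The relations say that $x_Fx_G=0$ for incomparable $F,G$, and that $\alpha=\sum_{F\ni e}x_F$ does not depend on $e\in E$.

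If $M$ is realizable over $\mathbb C$, this is the integral cohomology ring of a wonderful variety [DP, FY]. For arbitrary $M$, it still satisfies Poincaré duality, hard Lefschetz and the Hodge–Riemann relations [AHK]. There are even a $K$-ring and a tangent class [LLPP, Ch]. The variety itself is missing: by [AHK, Theorem 5.12], a smooth projective variety admits a Chow equivalence to the toric variety of $M$ only if $M$ is realizable. This leaves a topological question.

> If $M$ is not realizable, is there a closed manifold, or even a topological space, whose integral cohomology ring is $A^*(M)$?

In this paper we give a positive answer for all orientable matroids, in every rank. We make no claim about non-orientable matroids. The construction has three steps:
$$\boxed{\text{oriented matroid}}\ \xrightarrow{\text{angles}}\ \boxed{\text{homotopy }\mathbb P^d}\ \xrightarrow{\text{blow-ups}}\ \boxed{\text{finite complex}}\ \xrightarrow{\text{surgery}}\ \boxed{\text{manifold}}.$$

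**Example 1.1.** The Vámos matroid is orientable [BL], but it is not realizable over any field. The construction gives an almost complex $6$-manifold with even Betti numbers $(1,70,70,1)$. See Section 5.

### 1.1. Summary of the main results

There is one theorem for each step.

1. Theorem A represents an oriented matroid by a homotopy sphere with a free circle action.
2. Theorem B realizes its Chow ring as the cohomology of an explicit compact polyhedron.
3. Theorem C replaces this polyhedron by a smooth almost complex manifold.

### 1.2. Complex tropical linear spaces

An oriented matroid $M$ determines a closed cone $L(M)\subset\mathbb C^E$. A point $z$ lies in $L(M)$ if, for every signed circuit $C$, the terms $C_ez_e$ of largest modulus have $0$ in their convex hull. This cone is stable under $\mathbb C^\times$, so it has a projectivization $P(M)$. In general $P(M)$ is not a manifold, and its dimension is larger than that of a realization would be. Nevertheless it has the right homotopy type.

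**Theorem A.** *Let $M$ be an oriented matroid of rank $r\ge1$. Then $L(M)\setminus\{0\}$ is homotopy equivalent to $S^{2r-1}$. For every basis $B$, the coordinate projection $P(M)\to\mathbb P(\mathbb C^B)$ is a homotopy equivalence.*

### 1.3. Wonderful spaces

Near a point with zero set $F$, the cone $L(M)$ is the product of $L(M/F)$ and $L(M|F)$. The circle action on the second factor allows us to blow up. Doing so for all flats gives a space $\mathcal W(M)\subset\prod_F P(M|F)$.

**Theorem B.** *For every loopless oriented matroid $M$, the space $\mathcal W(M)$ is a simply connected compact polyhedron. Its integral cohomology ring is isomorphic to $A^*(M)$, with the $x_F$ in degree two.*

### 1.4. Wonderful manifolds

Let $S_i$ be the sum of the $x_F$ over the flats of rank $d+1-i$. Put $\alpha_0=\alpha$ and $\alpha_i=\alpha-S_1-\dots-S_i$.

**Theorem C.** *Let $M$ be a loopless orientable matroid of rank $d+1$. There is a closed, simply connected, smooth almost complex manifold $W$ of real dimension $2d$ with a ring isomorphism*
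$$H^*(W;\mathbb Z)\cong A^*(M),$$
*which places the $x_F$ in degree two and satisfies*
$$\int_W\alpha^d=1,\qquad c(TW)=\prod_{i=1}^{d}(1+S_i)\prod_{i=0}^{d}(1+\alpha_i).\tag{1.1}$$

The right-hand side of (1.1) is the total Chern class of Cheng's tangent class $T_M$ [Ch, Section 3]. The main difficulty in passing from Theorem B to Theorem C is the Kervaire invariant, which Chern numbers do not control. We handle it by proving that the surgery obstructions along all flats vanish at once.

### 1.5. Context and related work

#### 1.5.1. Chow rings and spaces

Feichtner and Yuzvinsky [FY] identify $A^*(M)$ with the Chow ring of a toric variety. That variety is usually not compact, and its cohomology is usually larger than $A^*(M)$ [Bi]. Its algebraic cobordism ring is computed in [GP].

With rational coefficients, a space with cohomology $A^*(M)\otimes\mathbb Q$ exists by Sullivan's theory [Sul], which gives no control over the integral ring. In rank three, a blow-up of $\mathbb P^2$ realizes $A^*(M)$ for trivial reasons. We know of no earlier integral realization in arbitrary rank for a general class of non-realizable matroids, even by a topological space.

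#### 1.5.2. Complexifications of oriented matroids

Folkman and Lawrence [FL] represent oriented matroids by pseudosphere arrangements. Swartz and Engström [Sw, En] represent all matroids by arrangements of homotopy spheres.

Following Salvetti [Sa], Björner and Ziegler [BZ] complexify pseudosphere arrangements inside $S^{2r-1}$. Their model does not come with a circle action, which is what a blow-up requires. Delucchi and Falk [DF] construct an action of $\mathbb Z/4$ on a model of the complement. Coron and Lyskov [CL] construct functorial models from topes, with a deletion–contraction pushout and a circle action on the fundamental groupoid. In rank three, Ruberman and Starkston [RS] complexify pseudolines to symplectic spheres in $\mathbb P^2$.

#### 1.5.3. Angle sets

The cone $L(M)$ is the set of covectors, in the sense of [An], over Viro's complex tropical hyperfield [Vi]. For a single circuit, it is the cone over the closure of the phase tropical pair of pants of Kerr and Zharkov [KZ].

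Elmaazouz and Helminck [EH, Section 4] compare a linear space with its angle set by applying McCord's theorem to products of sectors, whose preimages are convex. We use covers of this kind in Section 2. Since $L(M)$ has no linear structure, we replace convexity by an induction on minors. Lemma 2.6 is a variant of the results of Edelman and Walker on tope posets [EW].

### 1.6. Outline

Sections 2, 3 and 4 prove Theorems A, B and C respectively. Section 5 contains explicit formulae and an example.

### 1.7. Notation and conventions

1. Sign vectors are elements of $\{-1,0,1\}^E$. We write $X^0$ for the zero set of $X$, and $X\le Y$ if $X_e\in\{0,Y_e\}$ for all $e$. For $f\in X^0$, the vector $X\pm f$ is $X$ with entry $\pm1$ at $f$. Vectors on subsets of $E$ are extended by zero.
2. Oriented matroids are given by their signed circuits. We use two standard facts [BLSWZ, Sections 3.2, 3.3 and 3.7].
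   - **(O1)** If $C\ne-C'$ are circuits with $C_f=-C'_f\neq0$, there is a circuit $C''$ with $C''_f=0$ and $C''_e\in\{0,C_e,C'_e\}$ for all $e$.
   - **(O2)** Every circuit of $M/S$ is the restriction of a circuit of $M$. Conversely, if $C$ is a circuit of $M$ and $e\in\operatorname{supp}C\setminus S$, then $M/S$ has a circuit $C'\le C|_{E\setminus S}$ with $C'_e\ne0$.
3. Cohomology has integer coefficients, and $\mathbb P^n$ is complex projective space.
4. The spaces in Sections 2 and 3 are semialgebraic. Hence they are triangulable, and weak equivalences between them are homotopy equivalences.
5. We use the nerve theorem, for open covers and for covers by subcomplexes. We also use McCord's theorem [Mc, Theorem 6]: a map is a weak equivalence if it is one over every member of an open cover that is closed under intersections.

## 2. Angle sets of oriented matroids

In this section we prove Theorem A. We cover $L(M)\setminus\{0\}$ by sectors, show that the nonempty ones are contractible, and identify the nerve. Loops are allowed throughout the section.

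### 2.1. The complex tropical linear space

**Definition 2.1.** For $z\in\mathbb C^E$ and a nonzero sign vector $C$, put
$$\operatorname{in}_C(z)=\Big\{C_ez_e:\ e\in\operatorname{supp}C,\ |z_e|=\max_{f\in\operatorname{supp}C}|z_f|\Big\}.$$
We define
$$L(M)=\{z\in\mathbb C^E:\ 0\in\operatorname{conv}\operatorname{in}_C(z)\text{ for all circuits }C\},\qquad P(M)=(L(M)\setminus\{0\})/\mathbb C^\times.$$
The *angle set* of $M$ is $\Theta(M)=L(M)\cap(S^1)^E$. A sign vector $X$ is *acyclic* if no circuit satisfies $C\le X$.

**Example 2.2.** Suppose that the only circuits are $\pm(1,1,1)$. Then $\Theta(M)/S^1$ consists of two triangles joined at their vertices. Attaching the three discs $\{z_f=-z_g,\ |z_e|\le|z_f|\}$ gives the $2$-sphere $P(M)$.

**Lemma 2.3.**

1. *The set $L(M)$ is closed. Restriction maps it to $L(M|S)$, and the zero set of each of its points is a flat.*
2. *Suppose that $z|_S=0$, or that $|z_e|<|z_f|$ for all $e\in S$ and $f\notin S$. Then $z\in L(M)$ if and only if $z|_S\in L(M|S)$ and $z|_{E\setminus S}\in L(M/S)$.*
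3. *A point $\theta\in(S^1)^E$ lies in $\Theta(M)$ if and only if $T_\varphi(\theta)=\operatorname{sign}\operatorname{Re}(e^{-i\varphi}\theta)$ is acyclic whenever it has no zero entry.*

*Proof.* (1) Along a convergent sequence, we may assume that the indices of maximal modulus in $C$ are constant. They remain maximal in the limit, which proves closedness. The circuits of $M|S$ are circuits of $M$. Finally, if $z\in L(M)$ vanishes on all but one element of a circuit, it vanishes on that element too.

(2) The circuits supported in $S$ give the condition on $z|_S$. For any other circuit, the hypothesis gives $\operatorname{in}_C(z)=\operatorname{in}_{\bar C}(z)$, where $\bar C=C|_{E\setminus S}$. The circuits of $M/S$ occur among the $\bar C$. Conversely, apply (O2) to an element of maximal modulus in $\bar C$. This gives a circuit $C'$ of $M/S$ with $\operatorname{in}_{C'}(z)\subset\operatorname{in}_{\bar C}(z)$.

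(3) A finite set misses $0$ in its convex hull exactly when it lies in an open half-plane. The direction of this half-plane can be chosen generic. ∎

### 2.2. Acyclic sign vectors

**Lemma 2.4.** *Let $X$ be acyclic and let $f\in X^0$ be a non-loop. At least one of $X+f$ and $X-f$ is acyclic. Both are acyclic if and only if $X$ is acyclic in $M/f$.*

*Proof.* Circuits $C\le X+f$ and $C'\le X-f$ must both contain $f$. They are not opposite, since $f$ is not a loop. Then (O1) gives a circuit below $X$, a contradiction. The second statement is (O2) with $S=\{f\}$. ∎

For acyclic $X$, let $K(X)$ be the simplicial complex on the signed elements of $X^0$ whose faces are the sign vectors $X'$ on $X^0$ with $X+X'$ acyclic.

**Lemma 2.5.** *If $X$ is acyclic in $M/X^0$, then $K(X)\simeq S^{\operatorname{rk}X^0-1}$. Otherwise $K(X)$ is contractible.*

*Proof.* We use induction on $|X^0|$. If $X^0$ consists of loops, then $X$ is acyclic in $M/X^0$ and $K(X)=S^{-1}$. Otherwise choose a non-loop $f\in X^0$. By Lemma 2.4, $K(X)$ is the union of the closed stars of $+f$ and $-f$.

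If $X$ is not acyclic in $M/f$, only one of these vertices occurs, so $K(X)$ is a cone. In this case $X$ is not acyclic in $M/X^0$, by (O2). If $X$ is acyclic in $M/f$, the two stars meet in the complex $K(X)$ of $M/f$, again by Lemma 2.4. So $K(X)$ is homotopy equivalent to the suspension of that complex, and induction applies. ∎

**Lemma 2.6.** *Let $M$ be loopless, let $X$ be acyclic, and let $Y$ be acyclic with support $X^0$. Let $\Delta(X,Y)$ be the set of $t\in[-1,1]^{X^0}$ such that*
$$X+\big(Y_e\operatorname{sign}(a-t_e)\big)_{e\in X^0}$$
*is acyclic for every $a\in(-1,1)$ different from all the $t_e$. Then $\Delta(X,Y)$ is contractible.*

*Proof.* Let $\mathcal T(X)$ be the set of acyclic $T\ge X$ of full support, ordered by inclusion of the sets $\{e\in X^0:T_e=Y_e\}$. In the standard triangulation of the cube by chains of vertices, $\Delta(X,Y)$ is the order complex of $\mathcal T(X)$.

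We use induction on $|X^0|$. If $X+Y$ is acyclic, it is the maximum of $\mathcal T(X)$ and we are done. Suppose that it is not. The top element of any chain then has $T_f=-Y_f$ for some $f\in X^0$, and so does the whole chain. Hence the order complexes of the subposets $\mathcal T(X\pm f)$, for $f\in X^0$, cover that of $\mathcal T(X)$.

Their nonempty intersections come from the posets $\mathcal T(X+X')$ with $X+X'$ acyclic, by Lemma 2.4. These are contractible by induction. So the order complex of $\mathcal T(X)$ is homotopy equivalent to the nerve, which is $K(X)$.

Let $C\le X+Y$ be a circuit. It is not supported in $X^0$, since $Y$ is acyclic. By (O2), $X$ is not acyclic in $M/X^0$. Thus $K(X)$ is contractible by Lemma 2.5. ∎

### 2.3. Sectors

For sign vectors $X$ and $Y$, define the open *sector*
$$O_M(X,Y)=\{z\in L(M):\ X_e\operatorname{Re}z_e>0\text{ for }e\in\operatorname{supp}X,\ \ Y_e\operatorname{Im}z_e>0\text{ for }e\in\operatorname{supp}Y\}.$$
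If $C\le X$ or $C\le Y$ for a circuit $C$, then $\operatorname{in}_C(z)$ would lie in an open half-plane. So the sector is empty unless $X$ and $Y$ are acyclic.

**Proposition 2.7.** *If $X$ and $Y$ are acyclic, then $O=O_M(X,Y)$ is contractible.*

*Proof.* We use induction on $|E|$, and then on $|X^0\cap Y^0|$. Loops can be deleted. If $X=Y=0$, then $O=L(M)$ is a cone, so we exclude this case.

*Case 1: $X^0\cap Y^0=\varnothing$.* All coordinates are nonzero on $O$. The maps $z_e\mapsto z_e/|z_e|^a$, for $0\le a\le1$, preserve $L(M)$; for $a=1$ this uses closedness. They retract $O$ onto $O\cap\Theta(M)$.

Let $\Theta'\subset O\cap\Theta(M)$ be defined by the following conditions: $\theta_e$ is within angle $\pi/4$ of $X_e$ for $e\in\operatorname{supp}X$, and within angle $\pi/4$ of $iY_e$ for $e\in\operatorname{supp}Y$. We claim that every compact subset of $O\cap\Theta(M)$ can be deformed into $\Theta'$.

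Let $g_\delta:S^1\to S^1$ commute with multiplication by $i$, fix $1$, and collapse the arc $\delta\le\arg\le\pi/2-\delta$ to $e^{i\pi/4}$. Take it linear in the argument on the rest of the quadrant. Until its last moment, the straight-line homotopy of arguments from the identity to $g_\delta$ consists of homeomorphisms commuting with $-1$. These take open half-circles to open half-circles, so they preserve $\Theta(M)$ when applied to all coordinates. By closedness, so does $g_\delta$. The homotopy also preserves each open quadrant and fixes $\pm1$ and $\pm i$, so it preserves $O\cap\Theta(M)$. For small $\delta$, the map $g_\delta$ sends a given compact set into $\Theta'$. This proves the claim.

It remains to show that $\Theta'$ is contractible. On $\Theta'$, the coordinates in $\operatorname{supp}X\cap\operatorname{supp}Y$ are constant. Write the others as
$$\theta_e=iY_ee^{i\pi t_e/4}\quad(e\in X^0),\qquad \theta_e=X_ee^{i\pi t_e/4}\quad(e\in Y^0),\qquad t_e\in[-1,1].$$
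For $\varphi=\pi a/4$ with $|a|<1$, the vector $T_\varphi(\theta)$ is $X+(Y_e\operatorname{sign}(a-t_e))_{e\in X^0}$. For $\varphi=\pi/2+\pi a/4$, it is $Y+(-X_e\operatorname{sign}(a-t_e))_{e\in Y^0}$. Up to sign, these include all the $T_\varphi(\theta)$ without zero entries. Lemma 2.3(3) therefore gives
$$\Theta'\cong\Delta(X,Y|_{X^0})\times\Delta(Y,-X|_{Y^0}),$$
which is contractible by Lemma 2.6.

*Case 2: there is an $f\in X^0\cap Y^0$.* By Lemma 2.3(2), the closed subset $Z=O\cap\{z_f=0\}$ is $O_{M/f}(X,Y)$. Its complement is covered by the four sectors $O_M(X\pm f,Y)$ and $O_M(X,Y\pm f)$. By induction, these sectors and their intersections are empty or contractible.

Suppose that $X$ or $Y$ is not acyclic in $M/f$. Then $Z$ is empty, and the nerve of the cover is a cone by Lemma 2.4. So $O$ is contractible.

Otherwise $Z$ is contractible by induction. The preimages under $z_f$ of the four coordinate half-planes and of the four quadrants are all contractible. McCord's theorem shows that
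$$z_f:O\setminus Z\longrightarrow\mathbb C^\times\quad\text{is a homotopy equivalence.}\tag{2.1}$$

Take a point of $Z$, with zero set $F$. Then $f\in F\neq E$. By Lemma 2.3(2), this point has arbitrarily small contractible neighborhoods
$$V=V_0\times\{u\in L(M|F):|u|<\varepsilon\},$$
where $V_0\subset L(M/F)$ is open and contractible. The argument for (2.1) applies to the smaller matroid $M|F$ with $X=Y=0$. It shows that $z_f:V\setminus Z\to\mathbb C^\times$ is a homotopy equivalence.

Hence the local cohomology sheaves along $Z$ vanish except in degree two. In that degree we get the constant sheaf $\mathbb Z$, generated by the pullback of the generator of $H^2(\mathbb C,\mathbb C^\times)$. Since $Z$ is contractible, $z_f$ induces an isomorphism $H^*(\mathbb C,\mathbb C^\times)\cong H^*(O,O\setminus Z)$. Together with (2.1), this shows that $O$ is acyclic.

Each $V$ is simply connected and each $V\setminus Z$ is connected and nonempty. So every loop in $O$ can be pushed off $Z$. The generator of $\pi_1(O\setminus Z)=\mathbb Z$ is represented in some $V$, so it dies in $O$. Thus $O$ is simply connected, and hence contractible. ∎

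### 2.4. Proof of Theorem A

Call a linear map $p:\mathbb C^E\to\mathbb C^r$ *admissible* if $\ker p\cap L(M)=\{0\}$. Since zero sets are flats, the coordinate projection $p_B$ onto a basis $B$ is admissible. The following statement contains Theorem A.

**Theorem 2.8.** *We have $L(M)\setminus\{0\}\simeq S^{2r-1}$. Every admissible map induces homotopy equivalences $L(M)\setminus\{0\}\to\mathbb C^r\setminus\{0\}$ and $P(M)\to\mathbb P^{r-1}$.*

*Proof.* The sectors $O_M(\pm e,0)$ and $O_M(0,\pm e)$, for $e\in E$, cover $L(M)\setminus\{0\}$. By Proposition 2.7, the nerve theorem applies and the nerve is the join $K(0)*K(0)$. By Lemma 2.5, this is homotopy equivalent to $S^{2r-1}$.

If $r=1$, then $L(M)$ is a line and we are done. If $r\ge2$, then $P(M)$ is simply connected, and the Gysin sequence gives $H^*(P(M))=\mathbb Z[h]/(h^r)$ with $h=c_1(\mathcal O(1))$. An admissible map pulls $\mathcal O(1)$ back to $\mathcal O(1)$. So $P(M)\to\mathbb P^{r-1}$ is a homotopy equivalence, and so is the induced map of $\mathbb C^\times$-bundles. ∎

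**Lemma 2.9.** *The projections onto any two ordered bases are joined by a semialgebraic path of admissible maps.*

*Proof.* Since $\mathrm{GL}_r(\mathbb C)$ is connected, orderings and signs of the coordinates do not matter. By basis exchange, it suffices to treat $B'=(B\setminus b)\cup b'$. The circuit $C$ supported in $B\cup b'$ contains $b$ and $b'$. If $z\in L(M)$ vanishes on $B\setminus b$, then $C_bz_b=-C_{b'}z_{b'}$. So replacing the coordinate $z_b$ by $(1-a)z_b-aC_bC_{b'}z_{b'}$, for $0\le a\le1$, gives an admissible path. ∎

## 3. Wonderful spaces

In this section we blow up $P(M)$ one flat at a time and prove Theorem B. From now on, $M$ is loopless of rank $d+1$.

### 3.1. Points and charts

**Definition 3.1.** A *filter* is an upward closed set $\mathcal P$ of nonempty flats that contains $E$. We put
$$\mathcal W_{\mathcal P}(M)=\Big\{([z^F])\in\prod_{F\in\mathcal P}P(M|F):\ z^G|_F\in\mathbb Cz^F\text{ whenever }F\subset G\Big\}.$$
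This is a compact semialgebraic set. For $\mathcal P=\{E\}$ it is $P(M)$. When $\mathcal P$ consists of all nonempty flats, we denote it by $\mathcal W(M)$.

Every point $x$ has a *chain* $E=F_0\supsetneq\dots\supsetneq F_k$ in $\mathcal P$. Here $F_{i+1}$ is the zero set of $z^{F_i}$, and we stop when this zero set leaves $\mathcal P$. We call $\rho(x)=F_{k+1}\notin\mathcal P$ the *residual flat*.

For a flat $H$, let $i(H)$ be the largest $i\le k$ with $H\subset F_i$. If $H\in\mathcal P$, then $H\not\subset F_{i(H)+1}$, and so
$$[z^H]=[z^{F_{i(H)}}|_H].\tag{3.1}$$
Thus $x$ is determined by $[z^{F_0}],\dots,[z^{F_k}]$. Conversely, (3.1) turns any such data into a point.

Choose $e_i\in F_i\setminus F_{i+1}$, and normalize $z^{F_i}_{e_i}=1$ near $x$. Define coordinates $y_i$, $t_i$ and $u$ by
$$z^{F_{i-1}}=(y_{i-1},\,t_iz^{F_i})\quad(1\le i\le k),\qquad z^{F_k}=(y_k,u),\tag{3.2}$$
where $y_i\in\mathbb C^{F_i\setminus F_{i+1}}$, $t_i\in\mathbb C$ and $u\in\mathbb C^{\rho(x)}$.

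**Lemma 3.2.** *These coordinates identify a neighborhood of $x$ with an open subset of*
$$\prod_{i=0}^k\big\{y_i\in L((M|F_i)/F_{i+1}):y_{i,e_i}=1\big\}\times\mathbb C^k\times L(M|\rho(x)).$$
*The chain of a nearby point consists of $E$ and those $F_i$ with $t_i=0$. Its residual flat is the zero set of $u$.*

*Proof.* Near $x$, the $y_i$ have no small entries, while the $t_i$ and $u$ are small. By Lemma 2.3(2), the conditions $z^{F_i}\in L(M|F_i)$ are equivalent to the stated conditions on the $y_i$ and $u$. Formula (3.1), with $i(H)$ computed at $x$, remains valid nearby and defines the inverse map. For $H\subset G$ it gives $z^G|_H=t_{i(G)+1}\cdots t_{i(H)}z^H$, so compatibility holds. The last two statements follow from (3.2). ∎

**Definition 3.3.** Let $F\notin\mathcal P$ be a flat, possibly empty. Let $\lambda_F$ be the line bundle whose dual has fiber $\mathbb Cz^{F_{i(F)}}$ at $x$. Restriction of this line to $F$ defines a section $s_F$ of $\lambda_F\otimes\mathbb C^F$, with values in $\lambda_F\otimes L(M|F)$. Its zero set is
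$$Z_F=\{x:F\subset\rho(x)\}.$$

In the chart at $x$, the bundle $\lambda_F^{-1}$ is trivialized by $z^{F_{i(F)}}$. Indeed, suppose that at a nearby point the last member of the chain containing $F$ is $F_j$. Then restriction from $F_j$ to $F_{i(F)}$ is multiplication by $t_{j+1}\cdots t_{i(F)}\ne0$.

We record three consequences, for flats $F,G\notin\mathcal P$.

- **(Z1)** Forgetting the coordinates in $F$ identifies $Z_F$ with $\mathcal W_{\mathcal P/F}(M/F)$, where $\mathcal P/F=\{H\setminus F:F\subset H\in\mathcal P\}$. Indeed, this map is continuous, and it is bijective by (3.1) and Lemma 2.3(2). If $F\subset G$, it identifies $(\lambda_G,s_G|_{G\setminus F})$ with the pair attached to $G\setminus F$.
- **(Z2)** If $F\subset G$, restriction gives a bundle map $m:\lambda_F\to\lambda_G$ with $s_G|_F=m\,s_F$. It is invertible near $Z_G$, where both bundles come from the last member of the chain.
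- **(Z3)** If $F\vee G\in\mathcal P$, then $Z_F\cap Z_G=\varnothing$.

### 3.2. Blow-ups

For a space $X$, a line bundle $\lambda$ and a section $s$ of $\lambda\otimes\mathbb C^c$, put
$$\operatorname{Bl}_sX=\{(x,[v])\in X\times\mathbb P^{c-1}:s(x)\in\lambda_x\otimes\mathbb Cv\}.$$

Let $G\ne\varnothing$ be maximal among the flats outside $\mathcal P$, and let $c=\operatorname{rk}G$. Write $\mathcal W=\mathcal W_{\mathcal P}(M)$, $\mathcal W'=\mathcal W_{\mathcal P\cup\{G\}}(M)$, $Z=Z_G$ and $\lambda=\lambda_G$. By (Z1), $Z\cong\mathcal W(M/G)$.

**Proposition 3.4.**

1. *We have $\mathcal W'=\{(x,[v])\in\mathcal W\times P(M|G):s_G(x)\in\lambda_x\otimes\mathbb Cv\}$. So $\mathcal W'\to\mathcal W$ is a homeomorphism away from $Z$, and the preimage of $Z$ is $D=Z\times P(M|G)$.*
2. *A neighborhood of $Z$ in $\mathcal W$ is homeomorphic to a neighborhood of the zero section in the bundle of cones $\lambda|_Z\otimes L(M|G)$. On it, $\lambda$ is pulled back from $Z$ and $s_G$ is the fiber coordinate.*
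3. *If $p$ is admissible for $M|G$ and $s=p\,s_G$, then the map $q:\mathcal W'\to\operatorname{Bl}_s\mathcal W$, $(x,[v])\mapsto(x,[pv])$, is a homotopy equivalence. The same holds over $[0,1]$ for a semialgebraic path of admissible maps.*

*Proof.* (1) Let $G\subset H\in\mathcal P$. By (3.1), $z^H|_G$ is zero if $i(H)<i(G)$, and it is a nonzero multiple of $z^{F_{i(G)}}|_G$ if $i(H)=i(G)$. So all the compatibility conditions on $[z^G]$ reduce to the stated one.

(2) Points of $Z$ have residual flat exactly $G$. In the charts at these points, consider $(y,t,u)\mapsto(y,t,0)$. This map sets the coordinates in $G$ of every $z^H$ with $H\supsetneq G$ equal to zero, so it does not depend on the chart. It defines a retraction $\varrho$ of a neighborhood onto $Z$, and an isomorphism $\lambda\cong\varrho^*\lambda$. In each chart, $(\varrho,s_G)$ is the identity of $(y,t,u)$. It is therefore a local homeomorphism along $Z$ that is injective on $Z$. Since $Z$ is compact, it is a homeomorphism near $Z$.

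(3) Put $U=\{|s_G|\le\varepsilon\}$ for small $\varepsilon$, and let $R$ be the closure of its complement. Then
$$\mathcal W=R\cup_{\partial U}U,\qquad\mathcal W'=R\cup_{\partial U}U',\qquad\operatorname{Bl}_s\mathcal W=R\cup_{\partial U}\operatorname{Bl}_sU.\tag{3.3}$$
Scaling the fibers retracts $U'$ onto $Z\times P(M|G)$, and $\operatorname{Bl}_sU$ onto $Z\times\mathbb P^{c-1}$. So $q$ is the identity on $R$, and a homotopy equivalence on $U'$ by Theorem 2.8. The gluing lemma gives the result. The same argument applies to a path. ∎

**Proposition 3.5.** *Every $\mathcal W_{\mathcal P}(M)$ is simply connected. Its cohomology is free and lies in even degrees at most $2d$. The top group is generated by the pullback of $h^d$ from $P(M)$. The Poincaré polynomials, with $t$ in degree two, satisfy*
$$\operatorname{Poin}(\mathcal W')=\operatorname{Poin}(\mathcal W)+(t+\dots+t^{c-1})\operatorname{Poin}(\mathcal W(M/G)).\tag{3.4}$$
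*If $c\ge2$, the space $R$ in (3.3) is simply connected.*

*Proof.* We use induction on the rank and on $|\mathcal P|$, starting from Theorem 2.8. If $c=1$, then $\mathcal W'=\mathcal W$. Let $c\ge2$. The space $\partial U$ fibers over $Z$ with fiber homotopy equivalent to $S^{2c-1}$. So $\partial U$, $U$ and $U'$ are simply connected. Van Kampen's theorem gives $\pi_1(\mathcal W')=\pi_1(R)=\pi_1(\mathcal W)=1$.

Since $H^*(\mathcal W,Z)\cong H^*(\mathcal W',D)$, there is a long exact sequence
$$\cdots\to H^j(\mathcal W)\to H^j(\mathcal W')\oplus H^j(Z)\to H^j(D)\to H^{j+1}(\mathcal W)\to\cdots.$$
The groups of $\mathcal W$, $Z$ and $D$ are free and even, so it breaks into split short exact sequences. Those of $Z$ and $D$ vanish in degrees at least $2d$. The remaining claims follow. ∎

### 3.3. Proof of Theorem B

Build $\mathcal W(M)$ from $P(M)$ by adding one maximal missing flat at a time. Let $\mathcal O_G(1)$ be the pullback of $\mathcal O(1)$ from $P(M|G)$, and put $h_G=c_1(\mathcal O_G(1))$. At the step where $G$ is added, Proposition 3.4(1) turns $s_G$ into a section $t_G$ of
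$$\xi_G=\lambda_G\otimes\mathcal O_G(-1).$$
Pull these back to $\mathcal W(M)$, and put $x_G=c_1(\xi_G)$.

In a chart of $\mathcal W(M)$, the section $t_G$ is the coordinate $t_i$ if $G=F_i$. It is nowhere zero if $G$ is not in the chain. Hence $t_F$ and $t_G$ have no common zero when $F$ and $G$ are incomparable, and then $x_Fx_G=0$.

The restriction map $\mathcal O_E(-1)\to\mathcal O_G(-1)$ is given in the chart by $t_1\cdots t_{i(G)}$. Up to a unit, this is $\prod_{G\subset H\ne E}t_H$. Therefore
$$h_G=h_E-\sum_{G\subset H\ne E}x_H.\tag{3.5}$$
If $G$ is the closure of an element $e$, then $P(M|G)$ is a point, so $\sum_{H\ni e}x_H=h_E$. We obtain a ring homomorphism $\phi:A^*(M)\to H^{2*}(\mathcal W(M))$ with $\phi(\alpha)=h_E$.

We now use two known facts.

- The group $A^d(M)$ is free on $\alpha^d$, and the pairings $A^j(M)\times A^{d-j}(M)\to A^d(M)$ are perfect over $\mathbb Z$ [AHK, Section 5.3 and Theorem 6.19].
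- With $x_E=-\alpha$, the monomials $x_{G_1}^{m_1}\cdots x_{G_k}^{m_k}$ form a $\mathbb Z$-basis of $A^*(M)$, where $\varnothing=G_0\subsetneq G_1\subsetneq\dots\subsetneq G_k$ and $0<m_i<\operatorname{rk}G_i-\operatorname{rk}G_{i-1}$ [FY].

By Proposition 3.5, $\phi$ is an isomorphism in the top degree. The perfect pairing then provides an additive left inverse of $\phi$. Sorting the basis by $G_1$ shows that the Hilbert series of $A^*(M)$ satisfies the recursion obtained by summing (3.4) over all $G$. So $\phi$ is a split injection between free groups of the same finite rank, and hence an isomorphism. ∎

## 4. Normal maps and surgery

In this section we prove Theorem C. We start from the homotopy equivalence $P(M)\simeq\mathbb P^d$ and blow up the source and the target together. For the surgery theory we refer to [Br] and [Wa].

### 4.1. Zero loci and blow-ups

Let $X$ be a compact ANR, and let $\tau$ be a virtual complex bundle of rank $n$ on $X$. A *normal map* is a map $f:N\to X$ from a closed smooth $2n$-manifold, together with a stable isomorphism of real bundles $TN\cong f^*\tau$. Bordism classes of normal maps form a group $\Omega(X;\tau)$, which is a homotopy invariant. We identify classes that correspond under an isomorphism of virtual bundles on $X$.

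Let $s$ be a section of a complex bundle $V$ whose zero set $Z$ is an ANR. Perturb $f^*s$ slightly to a smooth transverse section. Its zero locus $N_Z$ maps to a neighborhood of $Z$ that deforms into $Z$. This defines the Gysin map
$$s^!:\Omega(X;\tau)\to\Omega(Z;\tau-V).$$
It is natural for maps of spaces along which $(V,s)$ is pulled back, and it is compatible with products. It depends only on $s$ near $Z$, and is unchanged by homotopies of $s$ with constant zero set. It also satisfies $(s_1,s_2)^!=s_2^!s_1^!$.

Now let $s$ be a section of $\lambda\otimes\mathbb C^c$, and let $Q=\mathbb C^c/\mathcal O(-1)$ on $\mathbb P^{c-1}$. The image $\sigma$ of $s$ in $\lambda\otimes Q$ is a section over $X\times\mathbb P^{c-1}$, with zero set $\operatorname{Bl}_sX$. Define
$$b_s(\mu)=\sigma^!\big(\mu\times[\mathbb P^{c-1}]\big)\in\Omega(\operatorname{Bl}_sX;\tau').$$
This class is represented by the ordinary blow-up of $N$ along $N_Z$. With $\xi=\lambda\otimes\mathcal O(-1)$, we have
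$$\tau'=\tau+\mathcal O(1)\otimes Q-\lambda\otimes Q=\tau+(c\,\mathcal O(1)-1)(1-\xi).\tag{4.1}$$
On $\operatorname{Bl}_sX$, the section $s$ defines a section $t$ of $\xi$. Away from $Z$, it identifies $\mathcal O(1)\otimes Q$ with $\lambda\otimes Q$, and there the normal map is unchanged.

Next we compare blow-ups with proper transforms. Let $s'$ be a section of $\lambda'\otimes\mathbb C^a$, with zero set $Y\supset Z$. Suppose that $s=(ms',s'')$, where $m:\lambda'\to\lambda$ is invertible near $Z$ and $s''$ has $b=c-a\ge1$ components.

On $\operatorname{Bl}_sX$, let $\tilde s'$ be the section given by $s'$ away from the exceptional set, and by the first $a$ coordinates $v'$ of $v$ near it. Here $v'$ is a section of $\mathcal O(1)\otimes\mathbb C^a$, and the two descriptions are glued by $t$. The zero set of $\tilde s'$ is $\operatorname{Bl}_{s''}Y$.

**Lemma 4.1.** *We have $\tilde s'^{\,!}\,b_s(\mu)=b_{s''}(s'^{\,!}\mu)$.*

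*Proof.* On a representative $N$ of $\mu$, perturb $s'$ to be transverse, with zero locus $N_Y$. Then perturb $s''$ to be transverse on $N_Y$, with zero locus $N_Z$. Together these give a transverse perturbation of $s$. Both sides are represented by the blow-up of $N_Y$ along $N_Z$, with the same map to $\operatorname{Bl}_{s''}Y$. It remains to compare the bundle data.

Away from $Z$, both sides have the data of $N_Y$. Near $Z$, identify $\lambda'$ with $\lambda$. The zero locus of $v'$ in $\mathbb P^{c-1}$ is $\mathbb P^{b-1}$. On it we have $Q=\mathbb C^a\oplus Q''$ and $\sigma=(s',\sigma'')$. Interchanging the order of the zero loci gives
$$v'^{\,!}\sigma^!\big(\mu\times[\mathbb P^{c-1}]\big)=\sigma^!\big(\mu\times[\mathbb P^{b-1}]\big)=\sigma''^{\,!}\big(s'^{\,!}\mu\times[\mathbb P^{b-1}]\big).$$
This holds for the representing manifolds over a neighborhood of $Z$, and the bundle isomorphism involved is defined on the target.

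The two comparisons agree on the overlap. Indeed, the identifications used there are
$$\mathcal O(1)\otimes Q\cong\lambda\otimes Q,\qquad\mathcal O(1)\otimes Q''\cong\lambda\otimes Q'',\qquad\mathcal O(1)^{\oplus a}\cong\lambda^{\oplus a}.$$
Up to constant signs, all three are multiplication by $t$, so the first is the direct sum of the other two. The comparisons therefore glue to an isomorphism of virtual bundles on $\operatorname{Bl}_{s''}Y$ that identifies the two normal maps. ∎

### 4.2. Good classes

To avoid low dimensions, we multiply by $\Pi=\mathbb P^2\times\mathbb P^2$.

**Definition 4.2.** Let $X$ be simply connected. A class $\mu\in\Omega(X;\tau)$ is *good* if $\mu\times[\Pi]$ is represented by a homotopy equivalence, and $\langle c_n(\tau),\mu\rangle=\chi(X)$.

**Proposition 4.3.** *In the setting of Proposition 3.4, let $s=p\,s_G$ with $p$ admissible, and let $\mu\in\Omega(\mathcal W;\tau)$. If $\mu$ and $s^!\mu$ are good, then $b_s(\mu)$ is good.*

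*Proof.* For $c=1$ the blow-up is the identity, so let $c\ge2$.

*Step 1: making the tube linear.* In (3.3), take $U=\{|s|\le\varepsilon\}$. Let $D(V)$ and $S(V)$ be the disc and sphere bundles of radius $\varepsilon$ in $V=\lambda|_Z\otimes\mathbb C^c$. By Theorem 2.8, $s$ maps $\partial U$ to $S(V)$ by a fiberwise homotopy equivalence. Put
$$R_1=R\cup_{\partial U}S(V),\qquad X_1=R_1\cup_{S(V)}D(V).$$
The natural map $\mathcal W\to X_1$ is a homotopy equivalence, and $\lambda$ and $s$ descend to $X_1$. As in Proposition 3.4(3), it induces a homotopy equivalence of blow-ups. So we may replace $\mathcal W$ by $X_1$. The space $R_1\simeq R$ is simply connected by Proposition 3.5.

*Step 2: surgery.* This step is Browder's splitting argument. Multiply all spaces and classes by $\Pi$, and omit $\Pi$ from the notation. Then $X_1$ and $Z$ are Poincaré complexes, with fundamental classes given by $\mu$ and $s^!\mu$. By Mayer–Vietoris, $(R_1,S(V))$ is a Poincaré pair.

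Choose a representative $N\to X_1$ of $\mu$ that is transverse to $Z$. It splits as $N_R\cup D(V|_{N_Z})$. By assumption, $N_Z\to Z$ is bordant to a homotopy equivalence. Attach the disc bundle of $V$ over such a bordism to $N\times[0,1]$. This gives a new representative for which $N_Z\to Z$ is a homotopy equivalence, and hence so are the maps of disc and sphere bundles.

By additivity, the surgery obstruction of $N_R\to R_1$ relative to the boundary equals that of $N\to X_1$. It vanishes because $\mu$ is good. Since $R_1$ is simply connected and the dimension is at least five, surgery in the interior makes $N_R\to R_1$ a homotopy equivalence.

For this representative, the blown-up map
$$N_R\cup\operatorname{Bl}D(V|_{N_Z})\longrightarrow R_1\cup\operatorname{Bl}D(V)$$
is a homotopy equivalence on both pieces and on their intersection. So it is a homotopy equivalence.

*Step 3: the top Chern number.* We return to the original spaces. Put $h=c_1(\mathcal O(1))$ and $x=c_1(\xi)$, so that $c_1(\lambda)=h+x$. By (4.1),
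$$c(\tau')-c(\tau)=x\,\Phi\cdot c(\tau-V),\qquad\Phi=\frac{(1+x)(1+h)^c-(1+h+x)^c}{x},$$
where we also write $V$ for $\lambda\otimes\mathbb C^c$ on the whole space. The blow-down map has degree one. So the top Chern number changes by the value of $\Phi\cdot c(\tau-V)$ on the exceptional divisor $N_Z\times\mathbb P^{c-1}$.

Since $h^c=0$, the polynomial $\Phi$ has degree at most $c-1$. Hence only the top Chern class of $\tau-V$ on $N_Z$ contributes, multiplied by the value of $\Phi$ on a fiber. On a fiber we have $x=-h$, and the coefficient of $h^{c-1}$ in $\Phi$ is $c-1$. The change is therefore $(c-1)\chi(Z)$. By (3.4), this is also the change in Euler characteristic. ∎

For a flat $F\notin\mathcal P$ with basis $I$, write $s_F^!=(p_Is_F)^!$. By Lemma 2.9, this does not depend on $I$. For $F=\varnothing$ it is the identity.

Fix a sequence of filters from $\{E\}$ to the set of all nonempty flats, adding one flat at a time. Let $\tau_{\{E\}}=(d+1)\mathcal O_E(1)-1$, and define
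$$\tau_{\mathcal P\cup\{G\}}=\tau_{\mathcal P}+\big(\operatorname{rk}G\cdot\mathcal O_G(1)-1\big)(1-\xi_G).\tag{4.2}$$

**Theorem 4.4.** *For each filter $\mathcal P$ in the sequence, there is a class $\mu_{\mathcal P}\in\Omega(\mathcal W_{\mathcal P}(M);\tau_{\mathcal P})$ with $\langle h_E^d,\mu_{\mathcal P}\rangle=1$, such that $s_F^!\mu_{\mathcal P}$ is good for every flat $F\notin\mathcal P$.*

*Proof.* For $\mathcal P=\{E\}$, let $\mu_{\mathcal P}$ correspond to $[\mathbb P^d]$ under the homotopy equivalence $p_B$. By Lemma 2.9, it does not depend on the basis $B$. Given $F$, choose $B$ to contain a basis $I$ of $F$. By naturality, $s_F^!\mu_{\mathcal P}$ corresponds to the class of a linear subspace under $p_{B\setminus I}:P(M/F)\to\mathbb P^{d-\operatorname{rk}F}$. This map is a homotopy equivalence, so the class is good.

Suppose that $\mu=\mu_{\mathcal P}$ is constructed, and that $G$ is added next. Choose a basis $J$ of $G$, put $s=p_Js_G$, and define
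$$\mu'=q_*^{-1}\,b_s(\mu),$$
using the homotopy equivalence $q$ of Proposition 3.4(3). Its bundle is (4.2), by (4.1). Since the blow-down has degree one, $\langle h_E^d,\mu'\rangle=1$.

The class $\mu'$ does not depend on $J$. To see this, join two projections by a path as in Lemma 2.9. Blowing up $N\times[0,1]$ along the resulting section gives a bordism between the two classes. Its target is homotopy equivalent to $\mathcal W'\times[0,1]$, by Proposition 3.4(3).

Now let $F\notin\mathcal P\cup\{G\}$. If $F\not\subset G$, then $F\vee G\in\mathcal P$, so $Z_F$ is disjoint from $Z_G$ by (Z3). The blow-up changes nothing near $Z_F$, and $s_F^!\mu'=s_F^!\mu$ is good.

If $F\subsetneq G$, choose $J$ to contain a basis $I$ of $F$. By (Z2), Lemma 4.1 applies with $s'=p_Is_F$ and $s''=p_{J\setminus I}s_G$. On the exceptional set, the last member of the chain containing $F$ is $G$. So the section $p_Is_F$ of the new filter is the pullback of $\tilde s'$ under $q$. Therefore
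$$q_*\,s_F^!\mu'=b_{s''}(s_F^!\mu)\quad\text{on }\operatorname{Bl}_{s''}Z_F.$$

By (Z1), the space $Z_F$, the section $s''$ and the restriction of $q$ are exactly the data of Proposition 3.4 for the matroid $M/F$ and the flat $G\setminus F$. In particular, this restriction of $q$ is a homotopy equivalence. The classes $s_F^!\mu$ and $s''^{\,!}s_F^!\mu=s_G^!\mu$ are good by induction. Proposition 4.3 for $M/F$ shows that $s_F^!\mu'$ is good. ∎

### 4.3. Proof of Theorem C

Choose an orientation of $M$. Let $\mu$ and $\tau$ be given by Theorem 4.4 for the last filter. Taking $F=\varnothing$ shows that $\mu$ is good.

We first compute $c(\tau)$ in $H^*(\mathcal W(M))=A^*(M)$. By (4.2),
$$c(\tau)=(1+\alpha)^{d+1}\prod_{G\ne\varnothing,E}(1+x_G)\left(1-\frac{x_G}{1+h_G+x_G}\right)^{\operatorname{rk}G}.\tag{4.3}$$
Let $G$ have rank $d+1-i$. Since $x_G$ annihilates the variables of incomparable flats, (3.5) gives $x_G(h_G+x_G)^j=x_G\alpha_{i-1}^j$ for all $j$. Distinct flats of equal rank are incomparable. So the factors of rank $d+1-i$ multiply to
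$$(1+S_i)\left(\frac{1+\alpha_i}{1+\alpha_{i-1}}\right)^{d+1-i}.$$
The product over $i$ telescopes, and $c(\tau)$ is the right-hand side of (1.1).

Suppose that $d\ge3$. Since $\mathcal W(M)\times\Pi$ is homotopy equivalent to a closed manifold, $\mathcal W(M)$ satisfies Poincaré duality and $\mu$ has degree one. Multiplication by $\mathbb P^2$ preserves surgery obstructions [Wa, Theorem 9.9], so the obstruction of $\mu$ vanishes. As $\mathcal W(M)$ is simply connected and $2d\ge6$, the class $\mu$ is represented by a homotopy equivalence $W\to\mathcal W(M)$ from a closed smooth manifold.

Theorem B gives the cohomology ring of $W$. The normal map gives $W$ a stable complex structure with Chern class $c(\tau)$, and $\int_W\alpha^d=1$. Since $\mu$ is good, $\int_Wc_d(\tau)=\chi(W)$. On a closed connected manifold, a stable complex structure whose top Chern class is the Euler class is induced by an almost complex structure [Sut]. This proves the theorem for $d\ge3$.

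For $d\le1$, take $W=\mathbb P^d$. For $d=2$, blow up $\mathbb P^2$ at one point for each flat $G$ of rank two. The ring $A^*(M)$ is generated by $\alpha$ and these $x_G$, with $\alpha x_G=0$, $x_Gx_{G'}=0$ for $G\ne G'$, and $x_G^2=-\alpha^2$. This is the cohomology ring of the blow-up. The factors of rank one in (4.3) are trivial, and the others give the usual blow-up formula for Chern classes. ∎

## 5. Examples and explicit formulae

In this section we record the basic invariants of the manifolds of Theorem C. Write $W(M)$ for such a manifold. Formulae (3.4) and (4.3) give
$$\operatorname{Poin}W(M)=1+t+\dots+t^d+\sum_{G\ne\varnothing,E}(t+\dots+t^{\operatorname{rk}G-1})\operatorname{Poin}W(M/G),$$
$$c_1(W(M))=(d+1)\alpha-\sum_{G\ne\varnothing,E}(\operatorname{rk}G-1)\,x_G.$$

**Example 5.1.** The Vámos matroid has rank four and eight elements. It has $28$ flats of rank two. Its $41$ flats of rank three consist of $5$ with four elements and $36$ with three. Thus
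$$\operatorname{Poin}W=(1+t+t^2+t^3)+41(t+t^2)+28\,t(1+t)=1+70t+70t^2+t^3,$$
and $\int_Wc_3=142$.

**Remark 5.2.** The sets $\{t_G=0\}$ give $\mathcal W(M)$ a boundary with the combinatorics of a normal crossings divisor. The surgery keeps their cohomology classes, but we do not show that they become submanifolds of $W$ with the same homotopy types. Nor do we show that $W$ is unique, or that it is symplectic.
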